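\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Symp}{\mathrm{Symp}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\flux}{\mathrm{Flux}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\tS}{\widetilde{\Sigma}}

\begin{document}

\title[Commuting symplectomorphisms and free subgroups]{Fluxes of commuting symplectomorphisms on a surface and free subgroups}
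\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(S,\omega)$ be a closed connected symplectic surface of genus $l\ge2$. Kawasaki, Kimura, Matsushita and Mimura proved that commuting elements of $\Symp_0(S,\omega)$ have fluxes with zero cup product. We find the exact condition: two classes are the fluxes of commuting elements if and only if they have closed representatives whose wedge product vanishes at every point. These pairs form a set of dimension $3l$, while the cup product cuts out a set of dimension $4l-1$. For every other pair of classes, any two symplectomorphisms with these fluxes generate a group containing a non-abelian free group. More generally, we determine the subspaces spanned by the fluxes of groups without non-abelian free subgroups. The same restriction holds for groups of homeomorphisms preserving an arbitrary probability measure.
\end{abstract}

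\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main theorem}

Throughout, $S$ is a closed connected oriented surface of genus $l\ge 2$ and $\omega$ is a symplectic form on $S$. We write $\Symp_0(S,\omega)$ for the identity component of the symplectomorphism group. If $f$ is the time-one map of the symplectic isotopy generated by $X_t$, then
\[
\flux_\omega(f)=\int_0^1[\iota_{X_t}\omega]\,dt\in H^1(S;\RR)
\]
depends only on $f$, and $\flux_\omega$ is a surjective homomorphism. Our starting point is the following theorem.

\begin{thm}[Kawasaki--Kimura--Matsushita--Mimura {\cite[Theorem 1.1]{KKMM}}]\label{thm=KKMM}
If $f,g\in\Symp_0(S,\omega)$ commute, then $\flux_\omega(f)\smile\flux_\omega(g)=0$.
\end{thm}

In \cite{KKMM} this is proved by means of Py's Calabi quasimorphism and is extended to symplectic homeomorphisms. Together with Maruyama, the same authors later derived it from a general construction of bilinear forms out of invariant quasimorphisms \cite{KKMMM}.

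Two questions arise. Is the cup product the only obstruction to commuting? And how far from abelian must a group be when its fluxes are obstructed? Both are answered in terms of the following notion. A \emph{multicurve} is a finite, possibly empty, union of disjoint and pairwise non-isotopic essential simple closed curves. The real span of a set $T$ is denoted by $\langle T\rangle_\RR$.

\begin{definition}\label{def=dec}
A linear subspace $V\subset H^1(S;\RR)$ is \emph{decomposable} if there is a multicurve $C$ such that
\begin{enumerate}[(a)]
\item every class in $V$ vanishes on every component of $C$;
\item for every component $\Sigma$ of $S\setminus C$, the image of $V$ in $H^1(\Sigma;\RR)$ has dimension at most one.
\end{enumerate}
\end{definition}

\begin{thm}[Main theorem]\label{thm=main}
For a linear subspace $V\subset H^1(S;\RR)$, the following are equivalent.
\begin{enumerate}[$(1)$]
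\item $V$ is decomposable.
\item There is a linear map $v\mapsto\alpha_v$ from $V$ to the closed $1$-forms such that $[\alpha_v]=v$ and $\alpha_v\wedge\alpha_w=0$ identically for all $v,w\in V$.
\item There is a homomorphism $s\colon V\to\Symp_0(S,\omega)$ with $\flux_\omega\circ s=\mathrm{id}_V$.
\item $V\subset\langle\flux_\omega(G)\rangle_\RR$ for some subgroup $G$ of $\Symp_0(S,\omega)$ which contains no non-abelian free group.
\end{enumerate}
\end{thm}

The substance of the theorem is the implication $(4)\Rightarrow(1)$. Compared with Theorem~\ref{thm=KKMM}, it has a weaker hypothesis and a stronger conclusion, and by $(1)\Rightarrow(3)$ no further restriction on the fluxes is possible.

\begin{cor}[Fluxes of commuting pairs]\label{cor=pairs}
Two classes $v,w\in H^1(S;\RR)$ are the fluxes of commuting elements of $\Symp_0(S,\omega)$ if and only if they are represented by closed $1$-forms $\alpha,\beta$ with $\alpha\wedge\beta=0$ identically, if and only if $\langle v,w\rangle_\RR$ is decomposable. When these conditions fail, any $f,g\in\Symp_0(S,\omega)$ with fluxes $v,w$ generate a group containing a non-abelian free group. This applies in particular if $v\smile w\ne0$.
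\end{cor}

\begin{proof}[Proof of Corollary~$\ref{cor=pairs}$ modulo Theorem~$\ref{thm=main}$]
Closed forms with $\alpha\wedge\beta=0$ generate commuting flows (Lemma~\ref{lem=flows}). The rest follows from Theorem~\ref{thm=main} for $V=\langle v,w\rangle_\RR$.
\end{proof}

The converse of Theorem~\ref{thm=KKMM} turns out to fail for almost every pair.

\begin{cor}\label{cor=dim}
The set of pairs $(\flux_\omega(f),\flux_\omega(g))$ with $fg=gf$ has Hausdorff dimension $3l$. Hence it has measure zero in the $(4l-1)$-dimensional quadric $\{(v,w)\mid v\smile w=0\}$.
\end{cor}

The dimension count and an explicit example are in Subsection~\ref{subsec=count}. Next, a subspace satisfying (2) is isotropic. We thus obtain the following statement, which is proved in \cite[Corollary~1.3]{KKMM} for nilpotent groups.

\begin{cor}\label{cor=amenable}
Let $G\subset\Symp_0(S,\omega)$ be a subgroup without non-abelian free subgroups, for instance an amenable one. Then $\langle\flux_\omega(G)\rangle_\RR$ is isotropic, and so has dimension at most $l$.
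\end{cor}

\subsection{Strategy of the proof}

We use neither Theorem~\ref{thm=KKMM} nor Calabi quasimorphisms. Let $G$ be as in (4). By work of Garc\'ia-Sassi, Guih\'eneuf and Lessa \cite{GGL}, typical orbits of $h\in G$ with positive speed follow geodesics of a hyperbolic metric. These geodesics define a signed measure $\sigma_h$ on the unit tangent bundle, which determines the flux of $h$. The map $h\mapsto\sigma_h$ is weakly a quasimorphism, by a variant of the constructions in \cite{BG,GG,Po}. Therefore every linear combination of the $\sigma_h$ is approximated, up to scale, by a single one.

We cut $S$ along a maximal multicurve crossed by none of these measures, much as geodesic currents are decomposed in \cite{BIPP}. Suppose that the flux has rank at least two on a complementary component. We produce from this component an action of $G$ on a closed surface $F$, and an element of $G$ which is loxodromic on the fine curve graph of $F$. The absence of free subgroups then forces a subgroup of index at most two to fix a point at infinity. We bound the flux on the component by the Busemann quasimorphism of this point. This leaves room for rank one only.

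The results on individual homeomorphisms that we need are due to Garc\'ia-Sassi--Guih\'eneuf--Lessa \cite{GGL}, Guih\'eneuf--Militon \cite{GM} and Guih\'eneuf--Tal \cite{GT}. They are stated in Section~\ref{sec=prelim}. The fine curve graph has been used to find free subgroups by Bowden--Hensel--Webb \cite{BHW24} and Hensel--Le Roux \cite{HL}. The latter authors show that on the torus the fixed points at infinity of a loxodromic element determine its rotation set up to scale. Proposition~\ref{prop=bound} below is a higher genus estimate in the same spirit.

\subsection{$C^0$-version of the Main Theorem}

We prove $(4)\Rightarrow(1)$ without any smoothness of the maps or of the measure. Let $\Homeo_0(S)$ be the group of homeomorphisms isotopic to the identity. For a Borel probability measure $\mu$, let $\Homeo_0(S,\mu)$ be its subgroup of elements preserving $\mu$. The \emph{rotation vector} $\rho_\mu(h)\in H_1(S;\RR)$ of such an element is defined by
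\[
\langle\alpha,\rho_\mu(h)\rangle=\int_S\Bigl(\int_{t\mapsto h_t(x)}\alpha\Bigr)d\mu(x)
\]
for closed $1$-forms $\alpha$, where $h_t$ is any isotopy from the identity to $h$. Let $\theta_\mu(h)\in H^1(S;\RR)$ be its Poincar\'e dual. Then $\theta_\mu$ is a homomorphism. When $\mu$ is the normalized area, it is the mass flow homomorphism, and on $\Symp_0(S,\omega)$ it is a non-zero constant multiple of $\flux_\omega$ \cite{Fa}.

\begin{thm}[Main theorem in the $C^0$ setting]\label{thm=C0}
Let $\mu$ be a Borel probability measure on $S$, and let $G$ be a subgroup of $\Homeo_0(S,\mu)$ without non-abelian free subgroups. Then $\langle\theta_\mu(G)\rangle_\RR$ is decomposable.
\end{thm}

\subsection*{Organization of the paper}
Section~\ref{sec=prelim} collects known results. Section~\ref{sec=constr} proves $(1)\Rightarrow(2)\Rightarrow(3)$ and Corollary~\ref{cor=dim}. In Section~\ref{sec=measures} we define the measures $\sigma_h$ and the action on $F$. Section~\ref{sec=lox} contains two propositions on loxodromic elements, from which Theorems~\ref{thm=C0} and~\ref{thm=main} are deduced in Section~\ref{sec=proof}.

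\section{Preliminaries}\label{sec=prelim}

We fix a hyperbolic metric, with universal covering $p\colon\HH\to S=\HH/\Gamma$. For $h\in\Homeo_0(S)$, let $\tilde h$ be the lift obtained by lifting an isotopy from the identity. It commutes with $\Gamma$, the number $\|h\|=\sup_{x\in\HH}d(x,\tilde hx)$ is finite, and $\tilde h$ extends by the identity to $\partial\HH$. Let $\iota$ be the involution $v\mapsto -v$ of the unit tangent bundle $T^1S$. A function $\psi$ on $T^1S$ is \emph{odd} if $\psi\circ\iota=-\psi$. We regard $1$-forms as odd functions. Everything in this section will also be applied to closed hyperbolic surfaces other than $S$.

\subsection{Quasimorphisms}

A function $q\colon G\to\RR$ on a group is a \emph{quasimorphism} if its defect $D(q)=\sup_{g,h}|q(gh)-q(g)-q(h)|$ is finite. It is \emph{homogeneous} if moreover $q(g^n)=nq(g)$ for all $n\in\ZZ$. The homogenization $g\mapsto\lim_{n\to\infty} q(g^n)/n$ of a quasimorphism is a homogeneous quasimorphism.

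\begin{lem}\label{lem=cone}
Let $q\colon G\to\RR^k$ be a map whose coordinates are homogeneous quasimorphisms. Let $O\subset\RR^k$ be open and invariant under positive scalars. If $O$ meets $\langle q(G)\rangle_\RR$, then $O$ meets $q(G)$.
\end{lem}

\begin{proof}
Let $x=\sum_{i=1}^m t_iq(h_i)\in O$ and $g_N=h_1^{\lfloor Nt_1\rfloor}\cdots h_m^{\lfloor Nt_m\rfloor}$. Then $q(g_N)-Nx$ is bounded, so $q(g_N)\in O$ for large $N$.
\end{proof}

For an isometry $h$ of a Gromov hyperbolic geodesic space, put $\tau(h)=\lim d(x,h^nx)/n$. It is \emph{loxodromic} if $\tau(h)>0$. Gromov's classification of isometric actions and the Busemann quasimorphism give the following; see \cite[Section~3]{CCMT} and \cite[Section~4]{Man}.

\begin{prop}\label{prop=Busemann}
Let a group $G$ without non-abelian free subgroups act isometrically on a Gromov hyperbolic geodesic space, and let $\varphi\in G$ be loxodromic. After replacing $\varphi$ by $\varphi^{-1}$ if necessary, the stabilizer $G_0$ of the attracting point $\xi$ of $\varphi$ has index at most two. There is a homogeneous quasimorphism $B\colon G_0\to\RR$ with $|B|=\tau$, such that $B(h)>0$ exactly when $h$ is loxodromic with attracting point $\xi$.
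\end{prop}

\subsection{Geodesic laminations}

Geodesics are complete and have unit speed. Two geodesics \emph{cross} if they have a transverse intersection point. Two families of geodesics, such as laminations or flow-invariant subsets of $T^1S$, cross if they have members which cross. \emph{Recurrent} means recurrent in $T^1S$ in both time directions. For a geodesic $\gamma$ in $\HH$, we let $\pr_\gamma\colon\HH\to\RR$ be the nearest point projection, expressed in the parameter of $\gamma$.

A \emph{lamination} is a non-empty compact geodesic lamination. A \emph{piece} is a component of the complement of a geodesic multicurve; thus pieces are open, and $S$ is a piece. We use the following standard facts \cite{CEG,CB}.
\begin{enumerate}[(L1)]
\item Laminations form a compact set in the Hausdorff topology, and crossing is an open condition on laminations and geodesics.
\item A simple closed geodesic $c$ has a neighborhood such that every other simple geodesic entering it crosses $c$ or spirals onto $c$. Hence the laminations contained in a given piece form a compact set.
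\item A minimal lamination $\lambda$ which is not a closed geodesic lies in a piece $\Sigma_\lambda$ such that $\Sigma_\lambda\setminus\lambda$ consists of ideal polygons and crowns. A geodesic which meets $\Sigma_\lambda$ without crossing $\lambda$ is asymptotic, in at least one direction, to a leaf of $\lambda$. So its closure contains $\lambda$, and if it is recurrent then it is a leaf of $\lambda$.
\end{enumerate}
By (L3), a recurrent geodesic which does not cross $\lambda$ does not cross $\partial\Sigma_\lambda$.

\subsection{Tracking geodesics}

\begin{thm}[{\cite[Lemma~1.6, Theorems~B and~C]{GGL}}]\label{thm=track}
Let $h\in\Homeo_0(S)$ and let $\nu$ be an ergodic $h$-invariant probability measure. There is $\vartheta_\nu\ge0$ such that $d(\tilde x,\tilde h^n\tilde x)/|n|\to\vartheta_\nu$ as $n\to\pm\infty$, for the lifts $\tilde x$ of $\nu$-almost every $x$. Suppose that $\vartheta_\nu>0$. Then for almost every $x$ there is a geodesic $\gamma_{\tilde x}$, depending measurably and equivariantly on $\tilde x$, with
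\[
d\bigl(\tilde h^n\tilde x,\gamma_{\tilde x}(n\vartheta_\nu)\bigr)=o(|n|)\qquad(n\to\pm\infty).
\]
Moreover, the geodesic flow on $T^1S$ has an ergodic probability measure $\hat\nu$, with support $\Lambda_\nu$, such that for almost every $x$ the orbit defined by $\gamma_{\tilde x}$ has closure $\Lambda_\nu$ and equidistributes to $\hat\nu$ in both time directions.
\end{thm}

Let $\MM(h)$ be the set of ergodic measures with $\vartheta_\nu>0$. We call a point $x$ as above \emph{typical}, and we call $\gamma_{\tilde x}$ and its image in $S$ \emph{tracking geodesics} of $\nu$. They are recurrent in $S$. The lift of $\nu$ to a finite cover of $S$ is a finite combination of ergodic measures. We include in the meaning of ``typical'' that all preimages of $x$ in all finite covers are typical for such measures; this discards a null set. If $\tilde h^n\tilde x=T\tilde x$ with $1\ne T\in\Gamma$, the tracking geodesic of the periodic orbit of $x$ is the axis of $T$. We call its image in $S$ a \emph{periodic geodesic} of $h$.

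Measures $\nu,\nu'\in\MM(h)$, possibly equal, are \emph{transverse} if $\Lambda_\nu$ crosses $\Lambda_{\nu'}$. Consider the equivalence relation on $\MM(h)$ generated by transversality and by equality of the images of $\Lambda_\nu$ and $\Lambda_{\nu'}$ in $S$. A class $\NN$ is \emph{chaotic} if it contains a transverse pair. Put $\rho_\NN=\{\rho_\nu(h)\mid\nu\in\NN\}$ and $V_\NN=\langle\rho_\NN\rangle_\RR$.

\begin{thm}[{\cite[Theorem~F]{GGL}}]\label{thm=classes}
There are finitely many classes, and the following hold.
\begin{enumerate}[$(1)$]
\item The spaces $V_\NN$ of distinct classes are orthogonal for the intersection form.
\item If $\NN$ is not chaotic, then $\rho_\NN$ lies in a finite union of lines.
\item If $\NN$ is chaotic, then $\overline{\rho_\NN}$ is convex, contains $0$, and has the same interior in $V_\NN$ as $\rho_\NN$. Rotation vectors of periodic orbits are dense in this interior.
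\end{enumerate}
\end{thm}

\begin{thm}[{\cite[Theorem~E]{GT}}]\label{thm=GT}
Let $\nu\in\MM(h)$ belong to a non-chaotic class, and suppose that $\Lambda_\nu$ projects to a minimal lamination which is not a closed geodesic. Let $\gamma\subset\HH$ be the tracking geodesic of a lift of a $\nu$-typical point. Then $\pr_\gamma(\tilde h^ny)-\pr_\gamma(y)$ is bounded below, uniformly in $y\in\HH$ and $n\ge0$.
\end{thm}

We need only the following consequence. Its analogue for the torus goes back to Le Calvez and Tal \cite{LCT}.

\begin{cor}\label{cor=opposite}
Let $\nu_+,\nu_-\in\MM(h)$ satisfy $\Lambda_{\nu_-}=\iota\Lambda_{\nu_+}$, and suppose that this set projects to a minimal lamination $\lambda$ which is not a closed geodesic. Then $\Lambda_\nu$ crosses $\lambda$ for some $\nu\in\MM(h)$.
\end{cor}

\begin{proof}
Otherwise Theorem~\ref{thm=GT} applies to a tracking geodesic $\gamma$ of $\nu_+$. The same lower bound holds for the $\Gamma$-translates of $\gamma$ and their limits, and hence for every lift of a geodesic of $\Lambda_{\nu_+}$. If $y$ lifts a $\nu_-$-typical point, the reverse of $\gamma_y$ is such a lift. For it, the difference in Theorem~\ref{thm=GT} equals $-n\vartheta_{\nu_-}+o(n)$, a contradiction.
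\end{proof}

\subsection{The fine curve graph}

Let $F$ be a closed oriented surface of genus at least two. The vertices of the \emph{fine curve graph} $\CC^\dagger(F)$ are the essential simple closed curves in $F$, and disjoint curves are joined by an edge. This graph is connected and Gromov hyperbolic \cite{BHW22}. We write $d^\dagger$ for its metric. For homeomorphisms of $F$, the word loxodromic and the symbol $\tau$ refer to $\CC^\dagger(F)$.

\begin{thm}[{\cite[main theorem]{GM}}]\label{thm=GM}
For $h\in\Homeo_0(F)$ the following are equivalent:
\begin{enumerate}[$(1)$]
\item $h$ is loxodromic;
\item the set of rotation vectors of ergodic measures of $h$ has non-empty interior in $H_1(F;\RR)$;
\item $h$ is isotopic to a pseudo-Anosov map relative to a finite invariant set.
\end{enumerate}
\end{thm}

\section{Construction of commuting symplectomorphisms}\label{sec=constr}

\subsection{Realization of decomposable subspaces}

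\begin{lem}\label{lem=forms}
In Theorem~$\ref{thm=main}$, $(1)$ implies $(2)$.
\end{lem}

\begin{proof}
Let $C$ be as in Definition~\ref{def=dec}. Choose disjoint closed annular neighborhoods of its components, and in the interior of each annulus a compactly supported closed $1$-form Poincar\'e dual to the core. The classes of these forms span the kernel of $H^1(S;\RR)\to H^1(S\setminus C;\RR)$. Let $\Sigma$ be a component of $S\setminus C$ on which $V$ is non-zero. A generator of the image of $V$ in $H^1(\Sigma;\RR)$ vanishes on the peripheral curves, so it has a representative supported in $\Sigma$ away from the annuli. We have obtained closed forms with pairwise disjoint supports whose classes span a space containing $V$. Any two linear combinations of them have zero wedge product. It remains to choose a linear lift of $V$ to their span.
\end{proof}

For a closed $1$-form $\alpha$, define $X_\alpha$ by $\iota_{X_\alpha}\omega=\alpha$. The time-one map of $X_\alpha$ lies in $\Symp_0(S,\omega)$ and has flux $[\alpha]$.

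\begin{lem}\label{lem=flows}
If $\alpha,\beta$ are closed and $\alpha\wedge\beta=0$, then the flows of $X_\alpha$ and $X_\beta$ commute. Consequently, $(2)$ implies $(3)$ in Theorem~$\ref{thm=main}$.
\end{lem}

\begin{proof}
Since $\alpha\wedge\beta=\omega(X_\alpha,X_\beta)\,\omega$, the function $\omega(X_\alpha,X_\beta)$ vanishes. Up to sign it is a Hamiltonian of $[X_\alpha,X_\beta]$, so the bracket vanishes. For the last assertion, let $s(v)$ be the time-one map of $X_{\alpha_v}$.
\end{proof}

\subsection{The size of the set of decomposable pairs}\label{subsec=count}

\begin{proof}[Proof of Corollary~$\ref{cor=dim}$ modulo Theorem~$\ref{thm=main}$]
Fix a multicurve $C$, and let $g_1,\dots,g_k$ be the genera of the non-planar components of $S\setminus C$. The classes vanishing on the components of $C$ form a space which, by restriction, maps onto $\bigoplus_i\RR^{2g_i}$ with kernel of dimension $l-\sum_i g_i$. Linearly dependent pairs in $\RR^{2g_i}$ form an algebraic set of dimension $2g_i+1$. So the pairs whose span satisfies Definition~\ref{def=dec} for this $C$ form an algebraic set of dimension
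\[
2\Bigl(l-\sum_i g_i\Bigr)+\sum_i(2g_i+1)=2l+k .
\]
The largest possible $k$ is $l$, and there are countably many isotopy classes of multicurves. Now apply Corollary~\ref{cor=pairs}, and note that $3l<4l-1$.
\end{proof}

\begin{remark}
Here is an explicit example for $l=2$. Let $x_1,y_1,x_2,y_2$ be a symplectic basis of $H_1(S;\ZZ)$, and put
\[
v=x_1^*+\sqrt2\,y_1^*+\sqrt5\,y_2^*,\qquad w=x_2^*+\sqrt5\,y_1^*+\sqrt3\,y_2^* .
\]
Then $v\smile w=0$. If $\langle v,w\rangle_\RR$ were decomposable, the form $\Phi(x,y)=v(x)w(y)-v(y)w(x)$ would vanish on two independent integral classes. Indeed, take for $x$ a non-separating component of $C$ if there is one, and otherwise take $x,y$ in a handle of a component of $S\setminus C$. But the values of $\Phi$ on
\[
x_1\wedge x_2,\quad x_1\wedge y_1,\quad x_1\wedge y_2,\quad x_2\wedge y_1,\quad x_2\wedge y_2,\quad y_1\wedge y_2
\]
are $1,\sqrt5,\sqrt3,-\sqrt2,-\sqrt5,\sqrt6-5$. So the only integral bivectors killed by $\Phi$ are the multiples of $x_1\wedge y_1+x_2\wedge y_2$, and no non-zero multiple has the form $x\wedge y$. Hence any two symplectomorphisms with fluxes $v,w$ generate a group with a non-abelian free subgroup.
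\end{remark}

\section{Signed measures and actions on subsurfaces}\label{sec=measures}

\subsection{Construction of $\sigma_h$}

Let $h\in\Homeo_0(S,\mu)$, and let $\mu=\int\nu\,dP_h(\nu)$ be the ergodic decomposition of $\mu$ for $h$. Put
\[
m_h=\int_{\MM(h)}\vartheta_\nu\,\hat\nu\,dP_h(\nu),\qquad \sigma_h=\tfrac12(m_h-\iota_*m_h).
\]
These are a finite measure and a finite signed measure on $T^1S$, both invariant under the geodesic flow.

\begin{prop}\label{prop=qm}
For every Lipschitz function $\psi$ on $T^1S$, the map $h\mapsto\sigma_h(\psi)$ is a homogeneous quasimorphism on $\Homeo_0(S,\mu)$. For every closed $1$-form $\alpha$, we have $\sigma_h(\alpha)=\langle\alpha,\rho_\mu(h)\rangle$.
\end{prop}

\begin{proof}
Since $\sigma_h$ kills even functions, we may assume that $\psi$ is odd. Then $\sigma_h(\psi)=m_h(\psi)$. For $x,y\in\HH$, let $q(x,y)$ be the integral of $\psi$ along the oriented geodesic segment $[x,y]$.

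The points of contact of the inscribed circle cut the sides of a geodesic triangle into three pairs of segments of equal length, one pair at each vertex. Orient both segments of a pair towards their vertex. At distance $t$ from the points of contact, their unit tangent vectors are within $\mathrm{const}\cdot e^{-t}$ of each other. The boundary of the triangle runs through the two segments in opposite directions. As $\psi$ is odd and Lipschitz, it follows that
\begin{equation}\label{eq=triangle}
\sup_{x,y,z\in\HH}|q(x,y)+q(y,z)-q(x,z)|<\infty .
\end{equation}
By the invariance of $\mu$, the function $Q(h)=\int_Sq(\tilde x,\tilde h\tilde x)\,d\mu(x)$ is therefore a quasimorphism.

If $x$ is typical for $\nu\in\MM(h)$, then \eqref{eq=triangle} and the bound $|q(x,y)|\le\|\psi\|_\infty d(x,y)$ give
\[
q(\tilde x,\tilde h^n\tilde x)=q\bigl(\gamma_{\tilde x}(0),\gamma_{\tilde x}(n\vartheta_\nu)\bigr)+o(n)=n\vartheta_\nu\hat\nu(\psi)+o(n).
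\]
If $\vartheta_\nu=0$, the left side is $o(n)$ almost everywhere. By dominated convergence, the homogenization of $Q$ is $h\mapsto m_h(\psi)$. When $\psi=\alpha$ is a closed form, $Q(h)=\langle\alpha,\rho_\mu(h)\rangle$ is a homomorphism and equals its homogenization.
\end{proof}

Taking $\mu=\nu$ ergodic, we see that $\rho_\nu(h)=0$ if $\vartheta_\nu=0$, and that
\begin{equation}\label{eq=rot}
\langle\alpha,\rho_\nu(h)\rangle=\vartheta_\nu\,\hat\nu(\alpha)\qquad\text{for }\nu\in\MM(h).
\end{equation}

\subsection{Constructions of $h_\Sigma$ and $h_F$}\label{subsec=compress}

Let $C$ be a geodesic multicurve and $\Sigma$ a component of $S\setminus C$. Fix a component $\tS$ of $p^{-1}(\Sigma)$, with stabilizer $K\subset\Gamma$. Let $Z_c(\Sigma)$ be the space of closed $1$-forms with compact support in $\Sigma$. Let $\MM_\Sigma(h)$ be the set of $\nu\in\MM(h)$ whose tracking geodesics lie in $\Sigma$. A homeomorphism need not preserve $\Sigma$, but it acts on $\HH/K$, which is homeomorphic to $\Sigma$. We make this precise.

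For a boundary line $e$ of $\tS$, use Fermi coordinates $(s,t)$, where $s$ is the parameter along $e$ and $t$ is the signed distance from $e$, negative on $\tS$. Choose $\epsilon>0$ so small that the sets $\{t\ge-\epsilon\}$ of distinct boundary lines are disjoint, and choose a homeomorphism $\kappa\colon[-\epsilon,\infty)\to[-\epsilon,0)$. Define a $K$-equivariant homeomorphism $j\colon\HH\to\tS$ by $j(s,t)=(s,\kappa(t))$ on these sets and by the identity elsewhere. It is within $\epsilon$ of the nearest point projection onto the closure of $\tS$.

Let $h\in\Homeo_0(S)$. Since $\|h\|<\infty$, the change that $\tilde h$ makes in the coordinate $s$ tends to zero uniformly as $t\to\infty$. So $j\tilde hj^{-1}$ extends by the identity to the boundary lines of $\tS$. It therefore descends to a homeomorphism $h_\Sigma$ of $S$ which is the identity outside $\Sigma$. The same construction applies to isotopies. Thus $h\mapsto h_\Sigma$ is a homomorphism from $\Homeo_0(S)$ to itself, and $\tilde h_\Sigma=j\tilde hj^{-1}$ on $\tS$. All tracking geodesics of $h_\Sigma$ lie in the closure of $\Sigma$ and do not cross $C$.

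Suppose now that $\Sigma$ has positive genus. Fix a finite cover $\Sigma^\sharp=\tS/K^\sharp$ of $\Sigma$ of genus at least two. (If $\Sigma$ has genus one, use residual finiteness to choose a cover which unwraps some peripheral curve, and apply the Riemann--Hurwitz formula.) Let $F$ be the closed surface obtained by adding a point to each end of $\Sigma^\sharp$. The map $j\tilde hj^{-1}$ induces a homeomorphism $h_F$ of $F$, and $h\mapsto h_F$ is a homomorphism $\Homeo_0(S)\to\Homeo_0(F)$. For $\alpha\in Z_c(\Sigma)$, let $\alpha_F$ be its pullback to $\Sigma^\sharp$, extended by zero to $F$.

\begin{lem}\label{lem=transfer}
For every $\nu\in\MM_\Sigma(h)$ there is $\nu_\Sigma\in\MM_\Sigma(h_\Sigma)$ with $\vartheta_{\nu_\Sigma}=\vartheta_\nu$ and $\hat\nu_\Sigma=\hat\nu$, and hence with the same rotation vector. There is also an ergodic measure $\nu_F$ of $h_F$ such that
\[
\langle\alpha_F,\rho_{\nu_F}(h_F)\rangle=\langle\alpha,\rho_\nu(h)\rangle\qquad\text{for all }\alpha\in Z_c(\Sigma).
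\]
\end{lem}

\begin{proof}
A $\nu$-typical point $x$ has a lift $\tilde x$ with $\gamma_{\tilde x}\subset\tS$, unique up to $K$. The measurable map $x\mapsto p(j\tilde x)$ intertwines $h$ and $h_\Sigma$. Let $\nu_\Sigma$ be the image of $\nu$; it is ergodic. As the nearest point projection is $1$-Lipschitz,
\[
d\bigl(\tilde h_\Sigma^n(j\tilde x),\gamma_{\tilde x}(n\vartheta_\nu)\bigr)\le\epsilon+d\bigl(\tilde h^n\tilde x,\gamma_{\tilde x}(n\vartheta_\nu)\bigr).
\]
So the speed and the tracking geodesics are unchanged, and by \eqref{eq=rot} so is the rotation vector. Let $\nu_F$ be an ergodic component of the lift of $\nu_\Sigma$ to $\Sigma^\sharp$. It projects to $\nu_\Sigma$, and the isotopy paths of $h_F$ in $\Sigma^\sharp$ project to those of $h_\Sigma$. This gives the last formula.
\end{proof}

\section{Loxodromic elements}\label{sec=lox}

\subsection{A criterion for being loxodromic}

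We keep the notation of Subsection~\ref{subsec=compress}, with $\Sigma$ of positive genus.

\begin{prop}\label{prop=criterion}
Let $h\in\Homeo_0(S)$ and put $k=h_\Sigma$. Assume that
\begin{enumerate}[\upshape(a)]
\item every lamination contained in $\Sigma$ is crossed by $\Lambda_\nu$ for some $\nu\in\MM_\Sigma(k)$;
\item $\langle\alpha,\rho_\nu(k)\rangle\ne0$ for some $\nu\in\MM_\Sigma(k)$ and some $\alpha\in Z_c(\Sigma)$.
\end{enumerate}
Then $h_F$ is loxodromic.
\end{prop}

We assume (a) and (b) in the next two lemmas. Let $\TT$ be the $K$-invariant set of all tracking geodesics of $k$ which are contained in $\tS$. By (b), it is not empty.

\begin{lem}\label{lem=connected}
The graph with vertex set $\TT$, in which crossing geodesics are joined by an edge, is connected and has at least one edge.
\end{lem}

\begin{proof}
Let $\TT_0$ be a component of the graph and $W$ the closed convex hull of its members. Since $\TT_0$ is connected, we have:
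\begin{itemize}
\item[$(*)$] if a geodesic crosses no member of $\TT_0$, then $W$ lies in one of the two closed half-planes that it bounds.
\end{itemize}
Suppose that a boundary line $\eta$ of $W$ lies in $\tS$. No member of $\TT$ crosses $\eta$: those of $\TT_0$ lie in $W$, and $(*)$ applies to the others. Therefore $(*)$ applies to every $K$-translate of $\eta$, and no such translate crosses $\eta$. So $p(\eta)$ is simple, and its closure is a lamination crossed by no tracking geodesic of a measure in $\MM_\Sigma(k)$. By (a), its minimal sublaminations are components of $C$. By (L2), $\eta$ shares an endpoint $\zeta$ with a boundary line $e$ of $\tS$.

Let $T\in K$ be a non-trivial translation along $e$. By $(*)$, $W$ lies in the closed region between $T^{-1}\eta$ and $T\eta$. The point $\zeta$ is isolated in the ideal boundary of this region. It also lies in the closure of the set of endpoints of members of $\TT_0$. Hence some member ends at $\zeta$ and spirals onto $C$, contrary to recurrence.

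So no boundary line of $W$ lies in $\tS$, and $W$ is the closure of $\tS$. By $(*)$, every member of $\TT$ crosses a member of $\TT_0$.
\end{proof}

Theorem~\ref{thm=classes} provides periodic orbits with prescribed homology. Applying it in a finite cover, we obtain periodic orbits with prescribed crossings.

\begin{lem}\label{lem=periodic}
Every simple closed geodesic $c\subset\Sigma$ is crossed by a periodic geodesic of $k$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem=connected}, $\MM_\Sigma(k)$ is contained in one chaotic class. By (b) and Theorem~\ref{thm=classes}~(3), $k$ has a periodic geodesic $\delta$ with $\int_\delta\alpha\neq0$. It lies in $\Sigma$. Let $T\in K$ represent it.

We first choose a finite cover. Take lifts $\tilde Y_i\subset\tS$ of the one or two components of $\Sigma\setminus c$, with stabilizers $K_i\subset K$. The limit set of $K_i$ is a proper subset of that of $K$. So there is an open interval $J_i\subset\partial\HH$ which meets the limit set of $K$ and is disjoint from its translates by $K_i\setminus\{1\}$. Some $K$-conjugate of $T$ has both fixed points in $J_i$. For a high power $T_i$ of this conjugate, the ping-pong lemma gives $\langle K_i,T_i\rangle=K_i*\langle T_i\rangle$. Every finitely generated subgroup of $\Gamma$ is a retract of a subgroup of finite index (\cite{Sc}; see \cite{LR,Wi}). Hence there are a normal subgroup $\Gamma'\subset\Gamma$ of finite index and homomorphisms $\chi_i\colon\Gamma'\to\ZZ$ such that
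\begin{equation}\label{eq=chi}
\chi_i(K_i\cap\Gamma')=0,\qquad \chi_i(\langle T_i\rangle\cap\Gamma')\ne0 .
\end{equation}

Let $S'=\HH/\Gamma'$, let $\Sigma'$ be the image of $\tS$ in $S'$, and let $k'$ be the map induced by $\tilde k$. All lifts of $\delta$ to $\Sigma'$ are periodic geodesics of $k'$. By Lemma~\ref{lem=connected}, their measures lie in a single chaotic class $\NN'$ of $k'$. Thus their homology classes lie in $V_{\NN'}$.

Suppose that no periodic geodesic of $k$ crosses $c$. Then the rotation vector of each periodic orbit of $k'$ lies in the image of $H_1(Y';\RR)$, for one of the finitely many components $Y'$ of the complement in $S'$ of the preimage of $C\cup c$. These rotation vectors are dense in a non-empty open subset of $V_{\NN'}$, by Theorem~\ref{thm=classes}~(3). So a single $Y'$ carries all of $V_{\NN'}$, and with it the classes of all lifts of $\delta$ to $\Sigma'$.

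The pullback of $\alpha$ to $\Sigma'$, extended by zero, does not vanish on these classes. Hence $Y'\subset\Sigma'$. The group $K$ acts on $\Sigma'$ and permutes the lifts of $\delta$, so we may assume that $Y'$ is the image of some $\tilde Y_i$. By \eqref{eq=chi}, the class $\chi_i\in H^1(S';\ZZ)$ vanishes on $H_1(Y';\RR)$ but not on some lift of $\delta$ to $\Sigma'$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~$\ref{prop=criterion}$]
We finish by the argument of Llibre and MacKay \cite{LM}. If finitely many periodic geodesics in $\Sigma$ do not fill $\Sigma$, then Lemma~\ref{lem=periodic} gives another one which enlarges the subsurface that they fill. This can happen only finitely often. So finitely many periodic geodesics cut $\Sigma$ into discs and peripheral annuli, and their lifts do the same to $\Sigma^\sharp$. Let $P\subset F$ be the finite invariant set consisting of the preimages of the corresponding periodic orbits and the points of $F\setminus\Sigma^\sharp$.

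We claim that no positive power $h_F^m$ preserves the isotopy class relative to $P$ of a simple closed curve $c\subset F\setminus P$ which is essential in $F$. Suppose otherwise, and let $\tilde c\subset\tS$ be any lift of $c$. It has the same ideal endpoints as $\tilde k^m(\tilde c)$. So the isotopy lifts to an isotopy from $\tilde k^m(\tilde c)$ to $\tilde c$ which avoids the lifts of $P\cap\Sigma^\sharp$. For each such lift $z$, the points $z$ and $\tilde k^mz$ therefore lie on the same side of $\tilde c$. It follows that none of our periodic geodesics in $\Sigma^\sharp$ crosses the geodesic representative of $c$. But $c$ is essential and non-peripheral in $\Sigma^\sharp$, and these geodesics fill. This proves the claim.

Apply the Nielsen--Thurston classification relative to $P$ to a power $h_F^m$ which fixes $P$ pointwise. By the claim, all reducing curves bound discs in $F$, and the mapping class is not of finite order on the complement of the outermost discs. So it is pseudo-Anosov there. If we forget all but one point of $P$ in each outermost disc, then $h_F^m$ is isotopic to a pseudo-Anosov map relative to the remaining set. By Theorem~\ref{thm=GM}, $h_F^m$ is loxodromic, and so is $h_F$.
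\end{proof}

\subsection{Loxodromic elements with a common attracting point}

In this subsection $F$ is any closed oriented hyperbolic surface, with universal cover $\HH$.

\begin{prop}\label{prop=bound}
Let $\varphi,h\in\Homeo_0(F)$ be loxodromic with the same attracting point. Then for every ergodic measure $\nu$ of $h$ and every closed $1$-form $\alpha$,
\[
|\langle\alpha,\rho_\nu(h)\rangle|\le\|\alpha\|_\infty\,\|\varphi\|\,\frac{\tau(h)}{\tau(\varphi)} .
\]
\end{prop}

The idea of projecting complementary regions of curves to a filling geodesic is taken from Dowdall--Kent--Leininger \cite{DKL}. The limiting argument in Step~2 is that of Kobayashi \cite{Ko}.

\begin{proof}
\emph{Step 1: reduction to a filling geodesic.} By Theorem~\ref{thm=GM}, the set $E$ of rotation vectors of ergodic measures of $h$ has non-empty interior. By Theorem~\ref{thm=classes}, some chaotic class $\NN$ has $V_\NN=H_1(F;\RR)$, all other classes have zero rotation vectors, and $E$ lies in the closure of the interior of $\rho_\NN$. So the vectors of $E$ which lie in no proper rational subspace are dense in $E$. We may assume that $\rho_\nu(h)$ is such a vector.

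Then $\vartheta_\nu>0$. Let $z\in\HH$ lift a typical point and put $\gamma=\gamma_z$. The image of $\gamma$ crosses every simple closed geodesic $c$. For otherwise, by \eqref{eq=rot} and equidistribution, $\rho_\nu(h)$ would be carried by a component of $F\setminus c$, and so would lie in a proper rational subspace. By \eqref{eq=rot}, it is enough to show that
\[
\vartheta_\nu\le\vartheta':=\|\varphi\|\,\tau(h)/\tau(\varphi).
\]

Fix a simple closed geodesic $a$. The sequences $(h^na)_{n\ge0}$ and $(\varphi^ma)_{m\ge0}$ are quasi-geodesic rays in $\CC^\dagger(F)$ with the same endpoint. So there are integers $r$ and $m(n)\geq 0$ such that
\begin{equation}\label{eq=fellow}
d^\dagger(h^na,\varphi^{m(n)}a)\le r\quad\text{for all }n\geq 0,\qquad m(n)/n\to\tau(h)/\tau(\varphi).
\end{equation}
Let $\CC_r$ be the set of simple closed geodesics at distance at most $r$ from $a$ in the ordinary curve graph. By a \emph{region} of $c\in\CC_r$ we mean the closure of a component of the complement in $\HH$ of the lifts of $c$. Regions are convex.

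\emph{Step 2: projections of regions.} We claim that there are $L>0$ and a neighborhood $U\subset T^1F$ of the image of $\dot\gamma(0)$ with the following property:
\begin{itemize}
\item[$(**)$] if $\dot\gamma(s)$ projects into $U$, then $\pr_\gamma(H)\not\supset[s-L,s+L]$ for every region $H$ of every $c\in\CC_r$.
\end{itemize}
Suppose not. After applying deck transformations and shifting parameters, we find geodesics $\gamma_n\to\gamma$, curves $c_n\in\CC_r$ and regions $H_n$ of $c_n$ with $\pr_{\gamma_n}(H_n)\supset[-n,n]$. Then $H_n$ contains points converging to the two ends of $\gamma$, and hence segments converging to $\gamma$. Choose paths $c_n=c_n^0,\dots,c_n^r=a$ of simple closed geodesics in which consecutive terms do not cross. Pass to a subsequence such that $c_n^i$ converges to a lamination $\lambda^i$ for each $i$. Consecutive $\lambda^i$ do not cross, and the image of $\gamma$ does not cross $\lambda^0$.

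Let $\lambda$ be a minimal sublamination of $\lambda^0$. The image of $\gamma$ is recurrent and crosses every simple closed geodesic. So $\lambda$ is not a closed geodesic, and $\Sigma_\lambda=F$ by (L3). By (L3) again, every lamination not crossing $\lambda$ contains $\lambda$. By induction $\lambda\subset\lambda^i$ for all $i$. This is absurd, since $\lambda^r=a$.

\emph{Step 3: a chain of regions.} Fix $n$ and write $m=m(n)$. By \eqref{eq=fellow} there are curves $h^na=c_0,c_1,\dots,c_r=\varphi^ma$ in which consecutive terms are disjoint or equal. Their geodesic representatives $c_i^*$ lie in $\CC_r$. Choose $w\in\HH$ on no lift of any $c_i$, so close to $z$ that $d(w,z)\le1$ and $d(\tilde h^{-n}w,\tilde h^{-n}z)\le1$.

For each lift of $c_i$, the side containing $w$ is adjacent to one of the two arcs of $\partial\HH$ between its endpoints. Take the closed half-plane adjacent to that arc, and let $H_i$ be the intersection of these half-planes over all lifts. If $c_i=u(c_i^*)$ with $u\in\Homeo_0(F)$, then $H_i$ is the region of $c_i^*$ containing $\tilde u^{-1}w$, because $\tilde u$ fixes $\partial\HH$. In particular,
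\[
\tilde h^{-n}w\in H_0,\qquad\tilde\varphi^{-m}w\in H_r .
\]
Moreover $H_i\cap H_{i+1}\ne\emptyset$. Indeed, if $c_i$ and $c_{i+1}$ are disjoint and not isotopic, one $u$ serves for both. If they are disjoint and isotopic, they bound an annulus. Then $H_i$ and $H_{i+1}$ share a boundary line if $w$ lies over this annulus, and are equal otherwise.

Hence the $r+1$ intervals $\pr_\gamma(H_i)$ have connected union. This union contains the points
\[
\pr_\gamma(\tilde h^{-n}w)=-n\vartheta_\nu+o(n)\quad\text{and}\quad\pr_\gamma(\tilde\varphi^{-m}w)\ge-m\|\varphi\|-O(1)=-n\vartheta'+o(n).
\]
Suppose that $\vartheta_\nu>\vartheta'$. Then there is $\epsilon>0$ such that, for all large $n$, some $\pr_\gamma(H_i)$ contains a subinterval of $[-n\vartheta_\nu,0]$ of length $\epsilon n$. Since $\gamma$ equidistributes and $\hat\nu(U)>0$, for large $n$ the middle third of any such subinterval contains a time $s$ at which $\dot\gamma(s)$ projects into $U$. This contradicts $(**)$.
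\end{proof}

\section{Proofs of the $C^0$-version and the Main Theorem}\label{sec=proof}

\subsection{Proof of Theorem~\ref{thm=C0}}

Let $G$ and $\mu$ be as in Theorem~\ref{thm=C0}. Let $X\subset T^1S$ be the closure of the union of the supports of the $\sigma_h$ with $h\in G$. It is invariant under the geodesic flow. Let $C$ be a maximal geodesic multicurve not crossed by $X$. We show that $C$ satisfies Definition~\ref{def=dec} for $\langle\theta_\mu(G)\rangle_\RR$.

Let $c$ be a component of $C$. Its Poincar\'e dual is represented by a closed form $\alpha$ which vanishes near $c$ and is the differential of a bounded function on $S\setminus c$. The integrals of $\alpha$ over segments of geodesics of $X$ are then uniformly bounded. Since $\sigma_h$ is flow-invariant, $\sigma_h(\alpha)=0$ for $h\in G$. By Proposition~\ref{prop=qm}, $\theta_\mu(h)$ vanishes on $c$. This is condition (a) of Definition~\ref{def=dec}.

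Now fix a component $\Sigma$ of $S\setminus C$. By Poincar\'e duality on $\Sigma$, the restriction of $\theta_\mu(h)$ to $\Sigma$ may be identified with the linear form
\[
R(h)\colon Z_c(\Sigma)\to\RR,\qquad R(h)(\alpha)=\langle\alpha,\rho_\mu(h)\rangle=\sigma_h(\alpha).
\]
The map $R$ is a homomorphism. \emph{Assume for a contradiction that $\dim\langle R(G)\rangle_\RR\ge2$.} Since our classes vanish on the peripheral curves, $\Sigma$ has positive genus. So the surface $F$ of Subsection~\ref{subsec=compress} is defined; we give it a hyperbolic metric. Fix $\alpha_0\in Z_c(\Sigma)$ such that $h\mapsto\sigma_h(\alpha_0)$ is non-zero on $G$.

Let $\Omega$ be the set of unit vectors whose whole geodesic lies in $\Sigma$. It is invariant under the flow and under $\iota$, and $X\cap T^1\Sigma\subset\Omega$. For $\nu\in\MM(h)$, the number $\hat\nu(\Omega)$ is $1$ if $\nu\in\MM_\Sigma(h)$ and $0$ otherwise. Hence, for $h\in G$ and every continuous $\psi$ supported in $T^1\Sigma$,
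\begin{equation}\label{eq=local}
\sigma_h(\psi)=\sigma_h(\psi\mathbf 1_\Omega)=\frac12\int_{\MM_\Sigma(h)}\vartheta_\nu\,\hat\nu(\psi-\psi\circ\iota)\,dP_h(\nu).
\end{equation}
In particular, by \eqref{eq=rot},
\begin{equation}\label{eq=R}
R(h)(\alpha)=\int_{\MM_\Sigma(h)}\langle\alpha,\rho_\nu(h)\rangle\,dP_h(\nu)\qquad\text{for }\alpha\in Z_c(\Sigma).
\end{equation}

\begin{lem}\label{lem=exists}
There is $h\in G$ such that $h_F$ is loxodromic.
\end{lem}

\begin{proof}
We verify the assumptions of Proposition~\ref{prop=criterion}. By \eqref{eq=R} and Lemma~\ref{lem=transfer}, assumption (b) holds whenever $\sigma_h(\alpha_0)\ne0$.

\emph{Case 1: $X$ crosses every lamination contained in $\Sigma$.} Given such a lamination, choose a vector of $X$ based on it and transverse to it. Every neighborhood of this vector supports a Lipschitz function $\psi$ such that $h\mapsto\sigma_h(\psi)$ is non-zero on $G$. By (L1) and (L2), we find finitely many such functions $\psi_1,\dots,\psi_n$, supported in $T^1\Sigma$, with the following property: for every lamination in $\Sigma$ there is $i$ such that all geodesics through the support of $\psi_i$ cross it.

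A real vector space is not a finite union of proper subspaces. So Proposition~\ref{prop=qm} and Lemma~\ref{lem=cone} give $h\in G$ for which $\sigma_h(\alpha_0),\sigma_h(\psi_1),\dots,\sigma_h(\psi_n)$ are all non-zero. By \eqref{eq=local}, for each $i$ there is $\nu\in\MM_\Sigma(h)$ such that $\Lambda_\nu$ or $\iota\Lambda_\nu$ meets the support of $\psi_i$. By Lemma~\ref{lem=transfer}, assumption (a) holds.

\emph{Case 2: some minimal lamination $\lambda\subset\Sigma$ is not crossed by $X$.} By the maximality of $C$, $\lambda$ is not a closed geodesic. The components of $C$ do not cross $\lambda$, so $\Sigma_\lambda\subset\Sigma$. For $h\in G$, almost every geodesic for the finite invariant measure $|\sigma_h|$ is recurrent. By (L3), such a geodesic is a leaf of $\lambda$ or misses $\Sigma_\lambda$. Thus $X$ does not cross $\partial\Sigma_\lambda$, and the maximality of $C$ gives $\Sigma_\lambda=\Sigma$. It follows that the restriction of each $\sigma_h$ to $T^1\Sigma$ is carried by the set of unit vectors tangent to $\lambda$. Write this set as $\lambda^+\cup\lambda^-$, where $\lambda^+$ is a minimal set of the geodesic flow and $\lambda^-=\iota\lambda^+$. The sets $\lambda^\pm$ are equal or disjoint.

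We claim that there is $h\in G$ with
\begin{equation}\label{eq=both}
\sigma_h(\alpha_0)\ne0,\qquad m_h(\lambda^+)>0,\qquad m_h(\lambda^-)>0 .
\end{equation}
If $\lambda^+=\lambda^-$, the first condition implies the other two. Otherwise $R(h)(\alpha)=2\sigma_h(\alpha\mathbf 1_{\lambda^+})$, so the restrictions of the $\sigma_h$ to $\lambda^+$ span a space of dimension at least two. Hence some linear combination $\sigma$ of the $\sigma_h$ restricts to a non-zero signed measure of total mass zero on $\lambda^+$. There are then Lipschitz functions $\psi_1,\psi_2\ge0$, supported in $T^1\Sigma\setminus\lambda^-$, with $\sigma(\psi_1)>0>\sigma(\psi_2)$. After a small change of $\sigma$ within the span, we also have $\sigma(\alpha_0)\neq0$. Lemma~\ref{lem=cone} gives $h\in G$ with $\sigma_h(\psi_1)>0>\sigma_h(\psi_2)$ and $\sigma_h(\alpha_0)\ne0$. This $h$ satisfies \eqref{eq=both}.

By \eqref{eq=both}, ergodicity and Lemma~\ref{lem=transfer}, there are $\nu_\pm\in\MM_\Sigma(h_\Sigma)$ with $\Lambda_{\nu_\pm}=\lambda^\pm$. Corollary~\ref{cor=opposite}, applied to $h_\Sigma$, gives $\nu\in\MM(h_\Sigma)$ such that $\Lambda_\nu$ crosses $\lambda$. Its tracking geodesics meet $\Sigma$ and do not cross $C$, so $\nu\in\MM_\Sigma(h_\Sigma)$. By (L3), a lamination in $\Sigma$ either crosses $\lambda$ or contains $\lambda$. It is thus crossed by $\Lambda_{\nu_+}$ or by $\Lambda_\nu$, and assumption (a) holds.
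\end{proof}

\begin{proof}[End of the proof of Theorem~$\ref{thm=C0}$]
The group $G$ acts on $\CC^\dagger(F)$ through $h\mapsto h_F$, and by Lemma~\ref{lem=exists} some $\varphi\in G$ is loxodromic. Let $G_0$ and $B$ be given by Proposition~\ref{prop=Busemann}, so that $B(\varphi)>0$. This is the only place where we use the absence of free subgroups.

If $h\in G_0$ and $B(h)>0$, then $h_F$ and $\varphi_F$ have the same attracting point. By \eqref{eq=R}, Lemma~\ref{lem=transfer} and Proposition~\ref{prop=bound},
\begin{equation}\label{eq=final}
|R(h)(\alpha)|\le\|\alpha_F\|_\infty\,\|\varphi_F\|\,\frac{B(h)}{B(\varphi)}\qquad\text{for }\alpha\in Z_c(\Sigma).
\end{equation}
Now let $h\in G_0$ be arbitrary. For $n\geq 1$, let $m_n$ be the least integer with $nB(h)+m_nB(\varphi)>D(B)$. Then
\[
0<B(h^n\varphi^{m_n})\le2D(B)+B(\varphi).
\]
Applying \eqref{eq=final} to $h^n\varphi^{m_n}$, we see that $nR(h)(\alpha)+m_nR(\varphi)(\alpha)$ is bounded in $n$. Dividing by $n$ and letting $n\to\infty$, we obtain
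\[
R(h)=\frac{B(h)}{B(\varphi)}\,R(\varphi).
\]
Since $G_0$ contains the square of every element of $G$, the set $R(G)$ lies in a line. This contradicts our assumption. Hence condition (b) of Definition~\ref{def=dec} holds.
\end{proof}

\subsection{Proof of the Main Theorem}

\begin{proof}[Proof of Theorem~$\ref{thm=main}$]
Lemmas~\ref{lem=forms} and~\ref{lem=flows} give $(1)\Rightarrow(2)\Rightarrow(3)$. For $(3)\Rightarrow(4)$, take the abelian group $G=s(V)$. Finally, let $G$ be as in (4). Theorem~\ref{thm=C0} for the normalized area shows that $\langle\flux_\omega(G)\rangle_\RR$ is decomposable, and so is its subspace $V$.
\end{proof}

\end{document}
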